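\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\y}{\mathbf y}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}

\title{Lattice-Point Counting beyond Cone Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that counts exactly the lattice points of any planar semialgebraic set of bounded complexity, inside a box of area $A$, in time $A^{3/10+\eps}$ times a polynomial in the input length. In particular, the sums in Gauss's circle problem and Dirichlet's divisor problem can be evaluated in time $O(N^{3/10+\eps})$, which lowers the classical exponent $1/3$. We show that every signed decomposition of the corresponding disc into unimodular cones has $\Omega(N^{1/3})$ terms, so the algorithm is faster than any method that produces such a decomposition. In every fixed dimension, we count the lattice points of dilates of a positively curved algebraic body with an exponent below that of the size of the integer hull. We also prove a converse to Barvinok's theorem. Counting lattice points in the rational affine images of a fixed convex semialgebraic body takes polynomial time if the body is a polytope, and is $\#\mathrm P$-hard under randomized reductions otherwise.
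\end{abstract}

\maketitle

\section{Introduction}

For a bounded set $S\subseteq\RR^d$, write
\[
 \sigma_S(\y):=\sum_{\mathbf z\in S\cap\ZZ^d}\y^{\mathbf z},
 \qquad\text{so that}\qquad
 \#(S\cap\ZZ^d)=\sigma_S(\mathbf 1).
\]
If $S$ is a rational polytope and $d$ is fixed, Barvinok's algorithm \cite{Bar} finds in polynomial time an identity
\begin{equation}\label{eq:cones}
 \sigma_S(\y)=\sum_{i=1}^{M}c_i\,
 \frac{\y^{\mathbf a_i}}{\prod_{j=1}^d(1-\y^{\bb_{ij}})},
\end{equation}
where $\mathbf a_i\in\ZZ^d$ and each $(\bb_{i1},\ldots,\bb_{id})$ is a basis of $\ZZ^d$. Xin and Zhang \cite{XZ} recently obtained a second polynomial-time algorithm, in which Barvinok's geometric recursion is replaced by a calculus of constant terms. Its output again has the form \eqref{eq:cones}. Both algorithms are confined to polytopes, and both spend at least one operation on each cone. This leaves two questions. Does polynomial-time counting extend to any other convex shape? Where it does not, can one count faster than every cone decomposition allows?

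The oldest test cases are the sums of Gauss and Dirichlet,
\[
 \mathcal C(N):=\#\{(x,y)\in\ZZ^2:x^2+y^2\le N\},
 \qquad
 \mathcal D(N):=\#\{(x,y)\in\ZZ_{\ge1}^2:xy\le N\}.
\]
The dissections of Voronoi, Sierpi\'nski and Vinogradov replace the curve by about $N^{1/3}$ segments. They lead to exact algorithms with running time $N^{1/3+o(1)}$; see Tao, Croot and Helfgott \cite{TCH} and Sladkey \cite{Sla} for $\mathcal D(N)$, and Har-Peled \cite{HP} for planar integer hulls. We know of no earlier algorithm with a smaller exponent. For the disc, we show in Proposition~\ref{prop:lower} that every identity \eqref{eq:cones} has $M=\Omega(N^{1/3})$.

Our main result goes below this bound. Let $S\subseteq[0,X]\times[0,Y]$ be defined by a bounded number of polynomial equations and inequalities of bounded degree, with total binary length $L$. By Theorem~\ref{thm:main}, the number $\#(S\cap\ZZ^2)$ can be computed deterministically in time
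\[
 (XY)^{3/10+\eps}L^{O(1)}.
\]
The set need not be convex or smooth, and polynomial weights are allowed. In particular, $\mathcal C(N)$ and $\mathcal D(N)$ can be computed in time $O(N^{3/10+\eps})$. The proof has three parts.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item We cut the boundary into arcs, each lying in a parallelogram of area about $V$. Lattice reduction moves these parallelograms into a few fixed boxes with $O(V)$ lattice points, where every arc is very close to a parabola. All arcs can then share the same precomputed tables.
\item Parabolas have four parameters, which suggests tables of size $V^4$. We tabulate only three-parameter families, whose offset from a lattice point, the \emph{anchor}, is prescribed. A binary search that moves the anchor closer to the arc at each step recovers the fourth parameter. The tables then have size $V^{3+\eps}$.
\item The lattice points at which the arc and its parabola may disagree all lie on one conic. They can be sorted in advance and classified in bulk, so no estimate for the number of lattice points near a curve is needed.
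\end{enumerate}

Several of these tools have a history. Comparing short arcs modulo the symmetries of the lattice is central to the estimates of Iwaniec and Mozzochi \cite{IM}, and Elkies \cite{Elk} applies lattice reduction to short arcs in order to list nearby points. Sharing one computation among many pieces of a long sum is the idea behind the algorithms of Hiary \cite{Hia} for the zeta function and of Vishe \cite{Vis} for modular $L$-functions. Part (iii) uses the determinant argument of Bombieri and Pila \cite{BP}. The tables are built with standard range-searching tools \cite{CEGS,AM}. Our exponent, which is $3/5$ in terms of the diameter, also occurs in Swinnerton-Dyer's bound for lattice points \emph{on} a convex curve \cite{SD}.

Part (i) extends to every fixed dimension. For the dilate by $R$ of a positively curved algebraic body, Theorem~\ref{thm:higher} gives the running time $R^{d(d-1)/(d+1)-\delta}L^{O(1)}$ with an explicit $\delta>0$. The integer hull of such a dilate has on the order of $R^{d(d-1)/(d+1)}$ vertices \cite{BL}.

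Theorem~\ref{thm:converse} answers the first question in the negative, unless $\mathrm P^{\#\mathrm P}\subseteq\mathrm{BPP}$: among convex semialgebraic bodies, only polytopes admit polynomial-time counting in their affine images. For parabolas, hardness goes back to Manders and Adleman \cite{MA}; see also Nguyen and Pak \cite{NP}, and Sardari \cite{Sar} for a related result on circles. Those arguments use many lattice points lying exactly on a conic. For a general body such points are unavailable, and the rest of the boundary has to be made to cancel.

Section~\ref{sec:arcs} reduces planar counting to a local problem. Section~\ref{sec:tables} constructs the tables, and Section~\ref{sec:anchor} uses them to solve the local problem. The algorithm is stated in Section~\ref{sec:algorithm} and analyzed in Section~\ref{sec:complexity}. Sections~\ref{sec:higher} and~\ref{sec:converse} treat higher dimensions and hardness, and Section~\ref{sec:conclusion} lists open questions.

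\section{Regular arcs and the common local problem}\label{sec:arcs}

\subsection{Notation and basic operations}

Fix an integer $D\ge2$ and a real number $\eps>0$. The input consists of positive integers $X,Y$ and a set $S\subseteq[0,X]\times[0,Y]$, cut out of this box by a Boolean combination of sign conditions on at most $D$ integer polynomials of degree at most $D$. Its binary length is $L$. Constants may depend on $D$ and $\eps$, and $O^*(\cdot)$ also hides a factor $L^{O(1)}$. Time is measured on a random-access machine with logarithmic cost.

A set is \emph{simple} if it is given by sign conditions on $O(1)$ integer polynomials of degree $O(1)$ and binary length $L^{O(1)}$, in $O(1)$ variables. Boolean operations, projections, emptiness tests and cylindrical decompositions of simple sets take time $O^*(1)$, as does the approximation of the resulting algebraic numbers to $L^{O(1)}$ bits \cite{BPR}.

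The \emph{moments} of a bounded set $T\subseteq\RR^2$ are the numbers
\[
 \sum_{(x,y)\in T\cap\ZZ^2}x^iy^j\qquad(i+j\le D).
\]
They are additive in $T$, and they transform linearly under affine automorphisms of $\ZZ^2$. The moments of a rational polygon, with any choice of open and closed sides, can be computed in time $O^*(1)$ \cite{Bar,DHKW}. The same holds for a bounded simple subset of a rational line, since it is a union of $O(1)$ intervals and points.

Gauss's algorithm gives each rational planar lattice a \emph{reduced basis} $\bb_1,\bb_2$. It satisfies $|\bb_1|\le|\bb_2|$, and its angle lies between $\pi/3$ and $2\pi/3$.

\begin{lemma}[Flat case]\label{lem:flat}
Suppose that a rational affine map carries a simple set $T$ to a set of diameter $O(1)$, and carries $\ZZ^2$ to a translate of a lattice whose reduced basis has $|\bb_2|=\Omega(1)$. Then the moments of $T$ can be computed in time $O^*(1)$. This applies whenever $T$ lies in a given rational parallelogram of area $O(1)$.
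\end{lemma}

\begin{proof}
Lattice lines parallel to $\bb_1$ are at least $\frac{\sqrt3}{2}|\bb_2|$ apart. Only $O(1)$ of them meet the image of $T$, and we treat each separately. For the last assertion, map the parallelogram to a unit square. The image lattice has covolume $\Omega(1)$, and $|\bb_2|^2$ is at least the covolume.
\end{proof}

\subsection{Reduction to regular arcs}

\begin{definition}
Let $I$ be a half-open interval with integer endpoints, length $\ell$ and midpoint $x_c$. A \emph{regular arc} over $I$ is an analytic function $f$ on $[x_c-2\ell,x_c+2\ell]$, with simple graph, such that $0\le f\le Y$ on $I$ and
\begin{equation}\label{eq:regular}
 |f''|\asymp\lambda,\qquad
 f'''=O(\lambda/\ell),\qquad
 f''''=O(\lambda/\ell^2),
 \qquad\text{where }\lambda:=|f''(x_c)|.
\end{equation}
We allow $\lambda=0$. The \emph{size} of the arc is $A:=\lambda\ell^3$. Its two \emph{lower regions} are
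\[
 \{x\in I,\ 0\le y\le f(x)\}
 \qquad\text{and}\qquad
 \{x\in I,\ 0\le y<f(x)\}.
\]
\end{definition}

\begin{proposition}\label{prop:arcs}
In time $O^*(1)$, the moments of $S$ can be written as a signed sum of $O(\log 2X)$ terms. Each term is either known or is the moment vector of a lower region of a regular arc of size $O(XY)$.
\end{proposition}

\begin{proof}
Let $P$ be the squarefree part of the product of $y(y-Y)$ and the nonzero input polynomials. Implicit differentiation gives a polynomial $U$ such that every branch $y=f(x)$ of $P=0$ satisfies $f''=U(x,f)/P_y(x,f)^3$. Put
\[
 G(x,t):=\operatorname{Res}_y(P,\,tP_y^3-U)=\sum_j a_j(x)t^j.
\]
Then $G(x,f''(x))=0$. Moreover $G\ne0$, since $P$ and $P_y$ are coprime in $\QQ(x)[y]$. Let $Z$ consist of the complex roots of the nonzero $a_j$ and of the leading coefficient and discriminant of $P$ with respect to $y$. Thus $|Z|=O(1)$.

Start from $[0,X+1)$ and bisect at integers, as evenly as possible, every interval with $\ell>1$ and $\operatorname{dist}(x_c,Z)<8\ell$. Only $O(1)$ intervals are split at each level, so we end with $O(\log 2X)$ intervals. Over an interval of length one, the lattice points lie on one line and are treated directly.

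Let $I$ be one of the other intervals. The branches are holomorphic and pointwise distinct on the complex disc $|x-x_c|<8\ell$. Over $I$, each input polynomial has constant sign on each real branch and on each band between consecutive real branches. Hence $S$ is a union of such graphs and bands. Since $y=0$ and $y=Y$ are themselves branches, each of these pieces is a difference of two lower regions of branches with $0\le f\le Y$.

We verify \eqref{eq:regular}, assuming $f''\not\equiv0$. Divide $G$ by a power of $t$ so that $a_0\ne0$. On the complex disc $|x-x_c|\le4\ell$, every nonzero $a_j$ satisfies $|a_j(x)|\asymp|a_j(x_c)|$. In particular, $f''$ has no zero there. At each point, the two largest terms of the vanishing sum $\sum_j a_j(x)f''(x)^j$ have comparable moduli. Therefore $\log|f''(x)|$ lies within $O(1)$ of one of the $O(1)$ numbers
\[
 \frac1{j-i}\log\left|\frac{a_i(x_c)}{a_j(x_c)}\right|
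 \qquad(i<j,\ a_ia_j\ne0).
\]
The disc is connected, so $\log|f''|$ varies by $O(1)$ on it. Cauchy's estimates give the other two bounds in \eqref{eq:regular}.

Finally, the second difference of $f$ at the endpoints and midpoint of $I$ has modulus $\asymp\lambda\ell^2$, and this modulus is at most $2Y$. Since $\ell\le2X$, we get $A=O(XY)$.
\end{proof}

\subsection{The parabolic normal form}

Fix a regular arc whose size $A$ exceeds a sufficiently large constant $A_0$. Let $E$ be the simple set $\{y\le f(x)\}$ or $\{y<f(x)\}$, according to the lower region required. Put
\begin{equation}\label{eq:parameters}
 m:=\lceil A^{3/10}\rceil,\qquad h:=\ell/m,\qquad V:=A^{1/10},
\end{equation}
and divide $I$ into $m$ intervals $[x_i,x_i+h)$.

\begin{lemma}\label{lem:normal}
For each $i$, one can compute in time $O^*(1)$ rational affine coordinates $(\xi,\eta)$ with $\xi=(x-x_i)/h$, and rational numbers $\kappa=O(1/m)$ and $\omega\asymp m^{-2}$, with the following properties.
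\begin{enumerate}[label=\textup{(\alph*)}]
\item In these coordinates, $\ZZ^2$ is a lattice translate $\Lambda$ of covolume $\asymp1/V$.
\item For $|\xi|\le40$, the graph of $f$ is $\eta=\varphi(\xi)$, where $\varphi(\xi)=\xi^2+O(1/m)$ and $\varphi'=O(1)$.
\item Put
\[
 Q(\xi,\eta):=(\xi+\kappa\eta/2)^2-\eta.
\]
On $[-40,40]^2$, the inequality $Q>\omega$ implies $\eta<\varphi(\xi)$, and $Q<-\omega$ implies $\eta>\varphi(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le j\le3$, choose a rational $t_j$ within $\lambda h^2/m^2$ of $f^{(j)}(x_i)h^j/j!$. By \eqref{eq:regular}, we have $|t_2|\asymp\lambda h^2$ and $t_3=O(\lambda h^2/m)$. Set
\[
 \eta:=\frac{y-t_0-t_1\xi}{t_2},\qquad \kappa:=\frac{t_3}{t_2}.
\]
The covolume is $1/(h|t_2|)\asymp m^3/A\asymp1/V$, which proves (a). Since $40h\le\ell$, Taylor's formula and \eqref{eq:regular} give
\[
 \varphi(\xi)=\xi^2+\kappa\xi^3+O(m^{-2}),\qquad\varphi'(\xi)=O(1)
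 \qquad(|\xi|\le40).
\]
This proves (b). It also gives
\[
 Q(\xi,\varphi(\xi))=\xi^2+\kappa\xi\varphi(\xi)+\kappa^2\varphi(\xi)^2/4-\varphi(\xi)=O(m^{-2}).
\]
On any fixed bounded region, $\partial Q/\partial\eta=-1+O(1/m)<0$. Thus (c) holds when $\omega$ is a large constant multiple of $m^{-2}$.
\end{proof}

Let $\Pi$ be the parallelogram $\{0\le\xi<1,\ |\eta|\le2\}$. Over $[x_i,x_i+h)$, the graph of $f$ lies strictly between the two nonvertical sides of $\Pi$. If $y=g(x)$ is the lower one, then over this interval
\begin{equation}\label{eq:signed}
 \mathbf 1_{E\cap\{y\ge0\}}
 =\mathbf 1_{E\cap\Pi}+\mathbf 1_{\{0\le y<g(x)\}}-\mathbf 1_{\{g(x)\le y<0\}}.
\end{equation}
The last two sets are rational polygons. It remains to solve the \emph{local problem}, which is to compute the moments of $E\cap\Pi$.

\section{Tables for anchored parabolas}\label{sec:tables}

By a \emph{conic} we mean the zero set of any nonzero polynomial of degree at most two.

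\begin{lemma}[Prepared sets]\label{lem:prepared}
A finite set $T\subset\ZZ^2$, with coordinates of length $L^{O(1)}$, can be prepared in time $O^*(1+|T|)$ so that its moments are available in time $O^*(1)$. If $T$ lies on a conic, the moments of $T\cap E'$ are then also available in time $O^*(1)$, for every simple set $E'$.
\end{lemma}

\begin{proof}
Store the elements and the moments of $T$. Compute the $6\times6$ Gram matrix, over $T$, of the monomials of degree at most two. Its kernel is nonzero exactly when $T$ lies on a conic, and a kernel vector gives an equation of one. In that case, split the conic into $O(1)$ pieces, each of which is a point or a graph over an interval of one coordinate axis. Sort the points of $T$ on each piece and store the moments of all initial segments. A simple set meets each piece in $O(1)$ intervals and points, and we locate their endpoints by binary search.
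\end{proof}

We use the following known theorem on cuttings.

\begin{theorem}[\cite{CEGS,AM}]\label{thm:cutting}
There is an integer $r=r(\eps)\ge2$ with the following property. Given $n$ pairs of rational polynomials of degree at most two in three variables, each of length $L^{O(1)}$, one can compute deterministically, in time $O^*(n)$, a partition of $\RR^3$ into at most $r^{3+\eps}$ simple cells. On each cell, at most $n/r$ of the pairs contain a polynomial of nonconstant sign.
\end{theorem}

Indeed, by \cite{CEGS}, any $k$ such polynomials have constant signs on the cells of a partition of $\RR^3$ into $O(k^{3+\eps/2})$ cells, each described by an absolutely bounded number of polynomials of bounded degree. One applies this to a $\frac1{2r}$-net of size $k=O(r\log r)$, which can be found deterministically with $O(n)$ operations for constant $r$ \cite{AM,CM}. Each operation involves only boundedly many of the polynomials, so it costs $O^*(1)$.

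For $\mathbf p=(\theta,\beta,\gamma)$, define
\[
 q_{\mathbf p}(u,v):=(u+\theta v)^2+\beta u+\gamma v.
\]
For positive integer powers of two $a$ and $b$, put $W_{a,b}:=\ZZ^2\cap([-2a,2a)\times[-2b,2b))$. An \emph{integer rectangle} is a product of two intervals of $\ZZ$.

\begin{proposition}\label{prop:table}
Let $J$ be an interval or half-line with rational endpoints of length $L^{O(1)}$. In time $O^*((ab)^{3+\eps})$, one can build a table $\mathcal T(a,b,J)$ that answers the following query in time $O^*(1)$. Given an integer rectangle $\rho\subseteq W_{a,b}$ and $\mathbf p\in\QQ^3$ of length $L^{O(1)}$, it returns pointers to $O^*(1)$ disjoint prepared sets whose union is
\[
 \{\mathbf w\in\rho:q_{\mathbf p}(\mathbf w)\in J\}.
\]
\end{proposition}

\begin{proof}
First fix $\rho$ and put $n=|\rho|$. For each $\mathbf w\in\rho$, the condition $q_{\mathbf p}(\mathbf w)\in J$ is determined by the signs of a pair of quadratic polynomials in $\mathbf p$. Apply Theorem~\ref{thm:cutting}. Call $\mathbf w$ \emph{decided} on a cell if both signs are constant there. For each cell, prepare the set of decided points that satisfy the condition, and repeat the construction with the undecided points. Each repetition partitions all of $\RR^3$ afresh, so the descriptions of the cells do not grow.

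At depth $j$ there are at most $r^{(3+\eps)j}$ nodes, each with at most $n/r^j$ points. The total cost is therefore $O^*(n^{3+\eps})$. A query follows the cells containing $\mathbf p$ and collects $O(\log 2n)$ prepared sets. Every point is decided at exactly one step of this path, so these sets partition the answer.

Now build this structure for every product $\rho$ of two dyadic subintervals of the sides of $W=W_{a,b}$. Each point lies in $O(\log^2|W|)$ such products, so
\[
 \sum_\rho|\rho|^{3+\eps}\le|W|^{2+\eps}\sum_\rho|\rho|=O(|W|^{3+\eps}\log^2|W|).
\]
Any integer rectangle in $W$ is a disjoint union of $O(\log^2|W|)$ of them.
\end{proof}

\section{The re-anchoring step}\label{sec:anchor}

We return to the local problem, in the notation of Lemma~\ref{lem:normal}.

\begin{lemma}\label{lem:conic}
All points of $\Lambda\cap[-40,40]^2$ with $|Q|\le4\omega$ lie on one conic.
\end{lemma}

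\begin{proof}
For six such points, consider the determinant with rows $(1,\xi,\eta,\xi^2,\xi\eta,\eta^2)$. The coefficient of $\xi^2$ in $Q$ is one, so we may replace the fourth column by the values of $Q$. Hence the determinant is $O(\omega)=O(A^{-6/10})$.

An affine substitution of determinant $e$ acts with determinant $e\cdot e^3=e^4$ on the polynomials of degree at most two. Our determinant is therefore an integer multiple of the fourth power of the covolume of $\Lambda$, and this power is $\asymp A^{-4/10}$. For large $A_0$, the determinant must vanish. Thus the matrix formed from all the points has rank at most five, and a kernel vector gives the conic.
\end{proof}

Let $\bb_1,\bb_2$ be a reduced basis for $\Lambda$. If $|\bb_2|\ge1$, Lemma~\ref{lem:flat} solves the local problem. Assume from now on that $|\bb_2|<1$. Choose $\mathbf o\in\Lambda$ with $|\mathbf o|\le2$, and powers of two $a\ge b$ with
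\[
 8\le a|\bb_1|<16,\qquad 8\le b|\bb_2|<16.
\]
We identify $(u,v)\in\RR^2$ with $\mathbf o+u\bb_1+v\bb_2$, so that $\Lambda$ becomes $\ZZ^2$. Let $\Omega$ be the parallelogram $\{-a\le u<a,\ -b\le v<b\}$.

Points of $\Pi$ are at distance less than $5$ from $\mathbf o$, so the angle condition gives $|u\bb_1|,|v\bb_2|<6$ on $\Pi$. Also, $|\bb_1||\bb_2|$ is at least the covolume. In the coordinates $(\xi,\eta)$, we therefore have
\begin{equation}\label{eq:box}
 \Pi\subseteq\Omega\subseteq[-40,40]^2,\qquad ab=O(V).
\end{equation}

A table is \emph{standard} if it has the form $\mathcal T(a',b',J)$, where $a'b'=O(V)$ and each finite endpoint of $J$ is $k2^j$ for integers $k,j$ with $|k|\le6$ and $|j|\le L^{O(1)}$. There are only $O^*(1)$ standard tables, and they do not depend on which of the $m$ local problems is being solved.

\begin{proposition}[Re-anchoring]\label{prop:anchor}
Given the standard tables, the moments of $E\cap\rho$ can be computed in time $O^*(1)$ for every integer rectangle $\rho\subseteq\Omega$ in the coordinates $(u,v)$.
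\end{proposition}

\begin{proof}
The quadratic part of $Q$ is the square of a nonzero rational linear form in $(u,v)$. After interchanging $u$ and $v$ if necessary, there is a rational $c>0$ such that $q:=cQ$ has quadratic part $(u+\theta v)^2$. Put $\omega':=c\omega$. For every $\mathbf z_0\in\rho$, we can compute $\mathbf p$ such that
\[
 q(\mathbf z_0+\mathbf w)-q(\mathbf z_0)=q_{\mathbf p}(\mathbf w),
\]
and we have $\rho-\mathbf z_0\subseteq W_{a,b}$.

Assume that $\rho\ne\varnothing$. We maintain an anchor $\mathbf z_0\in\rho$ and a number $\Delta=2^j$, with $j\in\ZZ$, satisfying
\begin{equation}\label{eq:invariant}
 \Delta\ge\omega',\qquad |q(\mathbf z_0)|\le4\Delta.
\end{equation}
Start with any anchor and the least admissible $\Delta$. In each round, put $k:=\lfloor-q(\mathbf z_0)/\Delta\rfloor$, so that
\[
 |k|\le4,\qquad -\Delta<q(\mathbf z_0)+k\Delta\le0.
\]
Partition $\rho$ into $\rho_-$, $\rho_0$ and $\rho_+$, according to whether $q(\mathbf z)-q(\mathbf z_0)$ lies below, in, or above the interval $[(k-1)\Delta,(k+2)\Delta]$. Three queries to standard tables express these sets as unions of prepared sets translated by $\mathbf z_0$. By construction,
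\[
 q<-\Delta\ \text{ on }\rho_-,\qquad
 |q|\le2\Delta\ \text{ on }\rho_0,\qquad
 q>\Delta\ \text{ on }\rho_+.
\]
By Lemma~\ref{lem:normal}(c), one of $\rho_\pm$ is contained in $E$ and the other is disjoint from $E$. The sign of $t_2$ tells us which is which. There are three cases for $\rho_0$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\rho_0$ is empty, we are done.
\item If $\Delta<2\omega'$, then $|Q|\le4\omega$ on $\rho_0$. By Lemma~\ref{lem:conic}, each prepared set making up $\rho_0$ lies on a conic. Lemma~\ref{lem:prepared} gives the moments of $E\cap\rho_0$, and we are done.
\item Otherwise, take any point of $\rho_0$ as the new anchor and replace $\Delta$ by $\Delta/2$. This preserves \eqref{eq:invariant}.
\end{enumerate}
Since $Q=O(1)$ on $\Omega$, there are $O(\log m)$ rounds. All values of $\Delta$ have binary length $L^{O(1)}$, so only standard tables are used.
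\end{proof}

\begin{proposition}\label{prop:local}
Given the standard tables, the local problem can be solved in time $O^*(1)$.
\end{proposition}

\begin{proof}
Subdivide $\Omega$ recursively into four congruent half-open parallelograms. We split a cell only if it meets both $\partial\Pi$ and the graph of $\varphi$, and we stop at depth $\log_2(2a)$.

In the coordinates $(\xi,\eta)$, a cell at depth $j$ has diameter $O(2^{-j})$ and area $\Omega(4^{-j})$. By Lemma~\ref{lem:normal}(b), the graph has bounded slope and stays at distance $\Omega(1)$ from the sides $\eta=\pm2$ of $\Pi$. A cell that is split therefore lies within $O(2^{-j})$ of $(0,\varphi(0))$ or $(1,\varphi(1))$. Comparing areas shows that $O(1)$ cells are split at each depth. Hence there are $O(\log V)$ leaves.

A leaf that misses the graph lies inside or outside $E$, so it contributes a rational polygon or nothing. A leaf that misses $\partial\Pi$ lies inside or outside $\Pi$. Its lattice points form an integer rectangle, so its contribution is zero or is given by Proposition~\ref{prop:anchor}. Any other leaf has maximal depth and contains at most one lattice point, which we test directly. Finally, we convert the moments from the coordinates $(u,v)$ to the original ones.
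\end{proof}

\section{Algorithm}\label{sec:algorithm}

\begin{algorithm}\label{alg}
\leavevmode

\noindent\textbf{Input.} A set $S\subseteq[0,X]\times[0,Y]$ as in Section~\ref{sec:arcs}.

\noindent\textbf{Output.} The moments of $S$.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item Use Proposition~\ref{prop:arcs} to reduce to lower regions of regular arcs. Apply Steps 2--4 to each of them.
\item If the arc has size $A\le A_0$, approximate its tangent at $x_c$ by a rational line, with error at most $1/\ell$ over $I$. The arc then lies strictly between the nonvertical sides of a rational parallelogram over $I$ of area $O(1+A)$. Finish this arc by \eqref{eq:signed} and Lemma~\ref{lem:flat}.
\item If $A>A_0$, define $m$ and $V$ by \eqref{eq:parameters}. Build the standard tables by Proposition~\ref{prop:table}.
\item For each of the $m$ subintervals, compute the normal form of Lemma~\ref{lem:normal} and a reduced basis. Solve the local problem by Lemma~\ref{lem:flat} if $|\bb_2|\ge1$, and by Proposition~\ref{prop:local} otherwise. Add the polygon terms of \eqref{eq:signed}.
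\item Return the signed sum of all contributions.
\end{enumerate}
\end{algorithm}

\section{Complexity}\label{sec:complexity}

\begin{theorem}\label{thm:main}
Fix $D$ and $\eps>0$. Let $S$ be cut out of $[0,X]\times[0,Y]$ by sign conditions on at most $D$ integer polynomials of degree at most $D$, and let $w\in\ZZ[x,y]$ have degree at most $D$. Then $\sum_{\mathbf z\in S\cap\ZZ^2}w(\mathbf z)$ can be computed exactly and deterministically in time
\[
 (XY)^{3/10+\eps}L^{O(1)},
\]
where $L$ is the binary length of the input.
\end{theorem}

\begin{proof}
The sum is a linear combination of the moments of $S$. Algorithm~\ref{alg} returns these moments by Propositions~\ref{prop:arcs} and~\ref{prop:local}, Lemma~\ref{lem:flat} and \eqref{eq:signed}.

There are $O^*(1)$ arcs, each of size $A=O(XY)$, and Steps 1 and 2 cost $O^*(1)$. For a given arc, Step 3 builds $O^*(1)$ tables. By \eqref{eq:box} and Proposition~\ref{prop:table}, it costs $O^*(V^{3+\eps})$. Step 4 costs $O^*(m)$. Each coordinate change comes from a bounded number of rational approximations, one lattice reduction and one translation, so all data have length $L^{O(1)}$. The total for the arc is
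\[
 O^*(V^{3+\eps}+m)=O^*(A^{3/10+\eps}).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:classical}
For fixed $\eps>0$ and a fixed integer $k\ge0$, each of
\[
 \mathcal C(N),\qquad \mathcal D(N),\qquad \sum_{n\le N}\sum_{e\mid n}e^k
\]
can be computed deterministically in time $O(N^{3/10+\eps})$.
\end{corollary}

\begin{proof}
After an integer translation, the disc lies in a box of area $O(N)$. For the other two sums, use the weights $1$ and $x^k$, and split the range of $x$ into intervals $[2^j,2^{j+1})$. Each of the $O(\log N)$ pieces lies in a box of area $O(N)$. In all cases $L=O(\log N)$, so Theorem~\ref{thm:main} with $\eps/2$ gives the claim.
\end{proof}

No algorithm that writes down a decomposition \eqref{eq:cones} can achieve this running time.

\begin{proposition}\label{prop:lower}
If \eqref{eq:cones} holds for the disc $x^2+y^2\le N$, with arbitrary real coefficients $c_i$, then $M=\Omega(N^{1/3})$.
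\end{proposition}

\begin{proof}
Using $1/(1-\y^{\bb})=-\y^{-\bb}/(1-\y^{-\bb})$, make a generic linear form positive on every $\bb_{ij}$, and expand. On $\ZZ^2$, the indicator function of the disc becomes a linear combination of the indicator functions of $M$ shifted real cones. So there are $2M$ lines such that every convex set containing lattice points both inside and outside the disc meets one of them.

Put $R=\sqrt N$ and $t=R^{1/3}$, with $N$ large. There are $\Omega(t^2)$ primitive vectors $\mathbf u$ with $t\le|\mathbf u|\le2t$. Let $\mathbf p_{\mathbf u}$ be the point of the circle whose counterclockwise tangent has direction $\mathbf u$. Distinct directions differ by an angle $\Omega(t^{-2})$, so these points are $\Omega(t)$ apart.

Let $T_{\mathbf u}$ be the rectangle centered at $\mathbf p_{\mathbf u}$ with half-sides $t$ along the tangent and $2/t$ along the normal. Lattice lines parallel to $\mathbf u$ are at most $1/t$ apart, and consecutive lattice points on them are at most $2t$ apart. Hence $T_{\mathbf u}$ contains a lattice point on each side of the tangent, at a distance between $1/t$ and $2/t$ from it. The outer point is outside the disc. The inner point is inside, because $t^2+(R-1/t)^2<R^2$.

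Every $T_{\mathbf u}$ lies in the annulus $\bigl||\mathbf z|-R\bigr|\le3/t$. A line meets this annulus in at most two segments, each of length $O(\sqrt{R/t})=O(t)$. It therefore meets $O(1)$ of the rectangles, and $M=\Omega(t^2)$.
\end{proof}

\begin{remark}[Comparison with cone decomposition]
An arc of size $A$ cut into $m$ pieces gives parallelograms of area about $V=A/m^3$. The classical method takes $V\asymp1$ and has exponent $1/3$. Tables for all four parameters of a parabola would balance at $m=V^4$, with exponent $4/13$. Re-anchoring moves the balance to $m=V^3$, with exponent $3/10$.
\end{remark}

\section{Higher dimensions}\label{sec:higher}

We use the following result on range counting \cite{CSW,Mat}. For fixed $s$, any $n$ points of $\QQ^s$ can be preprocessed with $O(n^{s+\eps})$ arithmetic operations so that the number of points in an intersection of boundedly many half-spaces is found with $(\log 2n)^{O(1)}$ operations.

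\begin{theorem}\label{thm:higher}
Fix $d\ge2$ and an integer polynomial $P$ of degree $D$ such that $K=\{P\le0\}\subset\RR^d$ is a compact convex body, with smooth boundary of positive Gaussian curvature. Put $s=\binom{D+d}{d}-1$. For rational $R\ge1$ and $\mathbf v\in\QQ^d$ of total length $L$, the number $\#((RK+\mathbf v)\cap\ZZ^d)$ can be computed in time $R^{\alpha+\eps}L^{O(1)}$, where
\[
 \alpha=\frac{d(d-1)}{d+1+(d-1)/s}<\frac{d(d-1)}{d+1}.
\]
\end{theorem}

\begin{proof}
Constants may depend on $K$. We may assume that $0$ is interior to $K$ and that $R$ is large. Put $m=\lceil R^{\alpha/(d-1)}\rceil$ and $V=R^d/m^{d+1}$, so that $V^s\asymp m^{d-1}\asymp R^\alpha$.

Divide each facet of $[-1,1]^d$ into $m^{d-1}$ equal cubes. The cones over them, made suitably half-open, partition $\RR^d$. Each cone meets $\partial K$ in a patch of diameter $O(1/m)$. Approximating a tangent hyperplane gives a rational linear form $g$ with $|g|\asymp1$ and $|g-1|\le C/m^2$ on the patch. The part of the cone where $g<1-C/m^2$ lies in $K$, and we count its image in $RK+\mathbf v$ by Barvinok's algorithm. The part where $g>1+C/m^2$ misses $K$. Let $\Pi$ be the image of the remaining part.

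In the Euclidean norm defined by
\[
 \|\mathbf z\|^2=(m/R)^2|\mathbf z|^2+(m^2/R)^2g(\mathbf z)^2,
\]
the polytope $\Pi$ has diameter $O(1)$, and $\ZZ^d$ has covolume $\asymp1/V$. An LLL-reduced basis \cite{LLL} satisfies $\prod_i\|\bb_i\|\asymp1/V$, and its dual basis satisfies $\|\bb_i^*\|_*\asymp1/\|\bb_i\|$. In this basis, after an integer translation, $\Pi$ lies in a box at the origin whose sides are powers of two of order $1+1/\|\bb_i\|$.

Suppose first that every $\|\bb_i\|\le1$. The box then has $O(V)$ lattice points, and there are only $O^*(1)$ such boxes. Lift their points to $\QQ^s$ by the nonconstant monomials of degree at most $D$, and preprocess them once, at cost $O^*(V^{s+\eps})$. Membership in $\Pi\cap(RK+\mathbf v)$ is a conjunction of $O(1)$ linear inequalities in the lifted coordinates. Each such patch therefore costs $O^*(1)$.

For any other patch, we test every lattice point of the box. Their number is $O(V\prod_i(1+\|\bb_i\|))$. The dual vectors $\sum_ik_i\bb_i^*$ with integers $|k_i|\le\|\bb_i\|$ have dual norm $O(1)$. Since some $\|\bb_i\|>1$, at least a constant times $\prod_i(1+\|\bb_i\|)$ of them are nonzero. So we may charge $O^*(V)$ to each pair consisting of a patch and a nonzero $\mathbf k\in\ZZ^d$ with $\|\mathbf k\|_*=O(1)$.

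Put $U=m^2/R$. In such a pair, $|\mathbf k|=O(U)$, and $\mathbf k$ is within $O(m/R)$ of the line $\RR g$. Its angle with this line is thus $O(U/(m|\mathbf k|))$. The Gauss map of $\partial K$ is bi-Lipschitz, so a given $\mathbf k$ occurs for $O((U/|\mathbf k|)^{d-1})$ patches. Summing over $\mathbf k$ gives $O(U^d)$ pairs, at a total cost $O^*(VU^d)=O^*(m^{d-1})$.

The whole computation costs $O^*(V^{s+\eps}+m^{d-1})$, and rescaling $\eps$ finishes the proof.
\end{proof}

\section{A converse to Barvinok's theorem}\label{sec:converse}

We begin with the counting form of the construction of Manders and Adleman \cite{MA}, and include its short proof.

\begin{lemma}\label{lem:MA}
Given integers $b,H\ge1$ and $c$ in binary, it is $\#\mathrm P$-hard to compute
\[
 F(b,c,H):=\#\{i\in\ZZ:|i|\le H,\ i^2\equiv c\pmod b\}.
\]
\end{lemma}

\begin{proof}
Counting the vectors $\mathbf e\in\{\pm1\}^n$ with $\sum e_jw_j=t$ is a form of the counting subset-sum problem, which is $\#\mathrm P$-complete \cite{Sim}. We may assume that $3\nmid t$: triple the weights, append the weight $1$, and use the target $3t+1$.

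Let $B$ be the least power of $3$ exceeding $|t|+\sum|w_j|$. Let $p_1,\ldots,p_n$ be the first primes above $3$, let $q_j$ be the least power of $p_j$ exceeding $4nB$, and put $q=\prod q_j$. Choose $k_j\in[1,2B]$ such that $p_j\nmid k_j$ and $\theta_j:=k_jq/q_j\equiv w_j\pmod B$. Then $H:=\sum\theta_j<q/2$.

Modulo $q_j$, the number $H\equiv\theta_j$ is a unit. Thus $i^2\equiv H^2\pmod q$ holds exactly when $i\equiv\sum e_j\theta_j\pmod q$ for some $\mathbf e$, which is then unique. For $|i|\le H$, this congruence is an equality. For such $i$, the condition $i^2\equiv t^2\pmod B$ says that $\sum e_jw_j=\pm t$. Combine the two congruences into one modulo $b=Bq$. Then $F(b,c,H)$ is twice the required count.
\end{proof}

\begin{theorem}\label{thm:converse}
Fix a compact convex set $K\subset\RR^d$ with nonempty interior, semialgebraic over $\QQ$. Consider the problem of computing $\#(\psi(K)\cap\ZZ^d)$ for a given invertible rational affine map $\psi$.
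\begin{enumerate}[label=\textup{(\alph*)}]
\item If $K$ is a polytope, the problem is solvable in polynomial time.
\item Otherwise it is $\#\mathrm P$-hard under randomized reductions. More precisely, a randomized polynomial-time algorithm making two calls to it computes $F(b,c,H)$ with probability at least $2/3$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The affine forms defining the facets of $\psi(K)$ have coefficients in a fixed number field. Taking norms shows that their nonzero values at the lattice points of a bounding box have modulus at least $2^{-L^{O(1)}}$. Within that box, we may therefore replace the facet inequalities by rational ones of length $L^{O(1)}$ with the same integer solutions. Barvinok's algorithm then applies.

(b) The problem is equivalent to counting the points of a given rational lattice translate in $K$.

\emph{Reduction to the plane.} Finitely many connected analytic hypersurface pieces form an open dense subset of $\partial K$. If all were flat, then $\partial K$ would lie in finitely many hyperplanes, and $K$ would be a polytope. So some piece has nonzero normal curvature in some direction. A plane containing this direction and passing through the interior cuts $\partial K$ in a curve with a point of nonzero curvature. So does every nearby rational plane. A lattice translate in such a plane can be extended to $\RR^d$ by vectors so long that the other layers miss $K$. Hence we may assume that $d=2$.

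\emph{Normalization.} Take a boundary point with algebraic coordinates at which $\partial K$ is analytic with nonzero curvature. In suitable affine coordinates, $K$ lies locally above $y=x^2+\kappa x^3+O(x^4)$. The shear $x\mapsto x+\kappa y/2$ removes the cubic term. By convexity and compactness, all of $K$ then satisfies $y\ge c_0x^2$ for some $c_0>0$.

Put $T=C_1H^2$, and let $\delta$ be the largest power of $1/4$ with $\delta^{1/2}T^4\le c_1$. Here $C_1$ is a large constant and $c_1$ is a small one. Approximate the coordinate change by a rational one with error at most $\delta^5$. In the new coordinates, $K$ is contained in a fixed bounded set and satisfies $y\ge c_0x^2-O(\delta^5)$. For $|x|\le\delta T$, its vertical chord $[\varphi_-(x),\varphi_+(x)]$ satisfies
\begin{equation}\label{eq:chord}
 \varphi_-(x)=x^2+O(\delta^4T^4),\qquad \varphi_+(x)=\Omega(1).
\end{equation}

\emph{The two queries.} Put $\mu_0=\delta^{3/2}$, and let $\mu=\mu_0(1+j\delta^4)$, where $j$ is a uniformly random integer in $[0,\delta^{-4})$. Define
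\[
 \Lambda:=\{(\delta i,\ \delta^2(1+\mu)n):i,n\in\ZZ,\ n\equiv c\pmod b\},
 \qquad
 \tau:=\mu\delta^2(H^2+\tfrac12).
\]
All these data have polynomial length. We output
\begin{equation}\label{eq:difference}
 \#\bigl(K\cap(\Lambda+(0,\tau))\bigr)-\#\bigl(K\cap(\Lambda-(0,\tau))\bigr).
\end{equation}
A point of $\Lambda$ contributes to \eqref{eq:difference} only if it is within $\tau$ of an endpoint of the chord of $K$ on its own vertical line.

\emph{Lower endpoints with $|i|\le T$.} By \eqref{eq:chord}, the height of the point indexed by $(i,n)$ above the lower endpoint is
\[
 \delta^2\bigl((1+\mu)(n-i^2)+\mu i^2+O(\delta^2T^4)\bigr).
\]
Since $\delta^2T^4\le c_1\mu$, the error term has modulus below $\mu/4$. If $n\ne i^2$, the height has modulus at least $\delta^2/2>\tau$. If $n=i^2$, it has modulus less than $\tau$ when $|i|\le H$, and it exceeds $\tau$ when $|i|>H$. These endpoints therefore contribute exactly $F(b,c,H)$.

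\emph{All other endpoints.} Write the ordinate of such an endpoint as $\delta^2\nu$. Then $\nu=O(\delta^{-2})$, and $\nu$ does not depend on $\mu$. We have $\nu=\Omega(i^2)$ if $|i|>T$, and $\nu=\Omega(\delta^{-2})$ for an upper endpoint with $|i|\le T$. In particular, $\nu\ge2$.

A point of $\Lambda$ within $\tau$ of this endpoint satisfies
\[
 |(1+\mu)n-\nu|\le4\mu_0H^2<\tfrac12.
\]
As $\mu$ ranges over $[\mu_0,2\mu_0]$, this is possible for $O(1+\mu_0\nu)$ integers $n$, all of them $\asymp\nu$. For each such $n$, it confines $\mu$ to an interval of length $O(\mu_0H^2/\nu)$. That event has probability $O(H^2/\nu+\delta^4)=O(H^2/\nu)$. So this endpoint contributes with probability $O(H^2/\nu+\mu_0H^2)$.

Only $O(1/\delta)$ of the vertical lines meet $K$. The probability that any of these endpoints contributes is therefore
\[
 O\bigl(H^2/T+TH^2\delta^2+\delta^{1/2}H^2\bigr).
\]
This is below $1/3$ for suitable $C_1$ and $c_1$. Outside this event, \eqref{eq:difference} equals $F(b,c,H)$, and Lemma~\ref{lem:MA} completes the proof.
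\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Unless $\mathrm P^{\#\mathrm P}\subseteq\mathrm{BPP}$, the polynomial-time algorithms of \cite{Bar,XZ} extend to the affine images of no other convex semialgebraic body. For curved bodies, however, the size of a cone decomposition does not determine the cost of counting.

We have not shown that the exponent $3/10$ is optimal. Our tables also need about as much memory as time, whereas the classical method runs in polylogarithmic space, and it would be useful to beat $N^{1/3}$ with little memory. Theorem~\ref{thm:higher} does not use re-anchoring and assumes positive curvature, so there is room to improve both its exponent and its scope. Finally, Theorem~\ref{thm:converse} varies the lattice. It does not decide whether the one-parameter functions $\mathcal C(N)$ and $\mathcal D(N)$ are themselves $\#\mathrm P$-hard.

\begin{thebibliography}{99}

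\bibitem{AM} P.~K. Agarwal and J.~Matou\v sek, On range searching with semialgebraic sets, \emph{Discrete Comput. Geom.} 11 (1994), 393--418.

\bibitem{BL} I.~B\'ar\'any and D.~G. Larman, The convex hull of the integer points in a large ball, \emph{Math. Ann.} 312 (1998), 167--181.

\bibitem{Bar} A.~I. Barvinok, A polynomial time algorithm for counting integral points in polyhedra when the dimension is fixed, \emph{Math. Oper. Res.} 19 (1994), 769--779.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{BP} E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.

\bibitem{CEGS} B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas and M.~Sharir, A singly exponential stratification scheme for real semi-algebraic varieties and its applications, \emph{Theoret. Comput. Sci.} 84 (1991), 77--105.

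\bibitem{CM} B.~Chazelle and J.~Matou\v sek, On linear-time deterministic algorithms for optimization problems in fixed dimension, \emph{J. Algorithms} 21 (1996), 579--597.

\bibitem{CSW} B.~Chazelle, M.~Sharir and E.~Welzl, Quasi-optimal upper bounds for simplex range searching and new zone theorems, \emph{Algorithmica} 8 (1992), 407--429.

\bibitem{DHKW} J.~A. De~Loera, R.~Hemmecke, M.~K\"oppe and R.~Weismantel, Integer polynomial optimization in fixed dimension, \emph{Math. Oper. Res.} 31 (2006), 147--153.

\bibitem{Elk} N.~D. Elkies, Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction, in \emph{ANTS-IV}, Lecture Notes in Comput. Sci. 1838, Springer, 2000, 33--63.

\bibitem{HP} S.~Har-Peled, An output sensitive algorithm for discrete convex hulls, \emph{Comput. Geom.} 10 (1998), 125--138.

\bibitem{Hia} G.~A. Hiary, Fast methods to compute the Riemann zeta function, \emph{Ann. of Math.} 174 (2011), 891--946.

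\bibitem{IM} H.~Iwaniec and C.~J. Mozzochi, On the divisor and circle problems, \emph{J. Number Theory} 29 (1988), 60--93.

\bibitem{LLL} A.~K. Lenstra, H.~W. Lenstra and L.~Lov\'asz, Factoring polynomials with rational coefficients, \emph{Math. Ann.} 261 (1982), 515--534.

\bibitem{MA} K.~L. Manders and L.~Adleman, NP-complete decision problems for binary quadratics, \emph{J. Comput. System Sci.} 16 (1978), 168--184.

\bibitem{Mat} J.~Matou\v sek, Range searching with efficient hierarchical cuttings, \emph{Discrete Comput. Geom.} 10 (1993), 157--182.

\bibitem{NP} D.~Nguyen and I.~Pak, Complexity of short generating functions, \emph{Forum Math. Sigma} 6 (2018), e1.

\bibitem{Sar} N.~T. Sardari, Complexity of strong approximation on the sphere, \emph{Int. Math. Res. Not. IMRN} (2021).

\bibitem{Sim} J.~Simon, On the difference between one and many, in \emph{ICALP 1977}, Lecture Notes in Comput. Sci. 52, Springer, 1977, 480--491.

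\bibitem{Sla} R.~Sladkey, A successive approximation algorithm for computing the divisor summatory function, arXiv:1206.3369.

\bibitem{SD} H.~P.~F. Swinnerton-Dyer, The number of lattice points on a convex curve, \emph{J. Number Theory} 6 (1974), 128--135.

\bibitem{TCH} T.~Tao, E.~Croot and H.~Helfgott, Deterministic methods to find primes, \emph{Math. Comp.} 81 (2012), 1233--1246.

\bibitem{Vis} P.~Vishe, Rapid computation of $L$-functions for modular forms, \emph{Int. Math. Res. Not. IMRN} (2013), 1624--1656.

\bibitem{XZ} G.~Xin and Z.~Zhang, Polynomial-time lattice-point counting without Barvinok decomposition, arXiv:2608.11709.

\end{thebibliography}

\end{document}
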